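\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,theorem}
\theoremstyle{change}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Pf}{{\em Proof}. }
\newcommand{\EPf}{\hfill$\square$\medskip}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\CC}{\mathbf C}
\newcommand{\OO}{\mathcal O}
\newcommand{\UU}{\mathcal U}

\begin{document}

\title{\bf Osculating spaces of highest weight orbits\\ and degenerate flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An irreducible representation of a simple Lie algebra is filtered by the osculating spaces of its highest weight orbit. The associated graded module defines Feigin's degenerate flag variety, which in types $A$ and $C$ is a flat degeneration of the orbit. We answer in the negative the question whether this is so in all types. The obstruction is a relative version of Dadok's invariant. It fails to be additive for $E_7$, and this gives infinitely many counterexamples for $E_7$ and $E_8$. As a further application we prove Wahl's conjecture on Gaussian maps for all flag varieties in good characteristic.
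\end{abstract}

\section{Introduction}

The osculating spaces of the highest weight orbit $X_\lambda\subset\mathbf P(V_\lambda)$ of a complex simple Lie algebra $\g$ form a filtration of $V_\lambda$, also known as the PBW filtration. A vector group acts on the associated graded space $V^a_\lambda$, and the closure $X^a_\lambda$ of its orbit through the highest weight line is called a \emph{degenerate flag variety}. In this paper we attach an integer to the filtration and use it to compare $X^a_\lambda$ with $X_\lambda$. The definitions are collected in Section~\ref{sec:review}.

Degenerate flag varieties were introduced by Feigin in~\cite{F1}. In types $A$ and $C$ their theory rests on three facts (\cite{F1,FFiL,FFL1,FFL2}). The natural map $V^a_{\lambda+\mu}\to V^a_\lambda\otimes V^a_\mu$ is injective; the variety $X^a_\lambda$ is a flat degeneration of $X_\lambda$; and, like $X_\lambda$, it depends only on the support of $\lambda$. To our knowledge it has remained open whether these facts hold for every $\g$; see \cite{F2} for a survey of the subject. We show in Section~\ref{sec:proof} that none of them does.

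\begin{thm}\label{thm:main}
Let $\g$ be of type $E_7$ or $E_8$, and let $\omega_2$ be the fundamental weight of the short arm of the Dynkin diagram. Write $V_m$, $V^a_m$, $X_m$, $X^a_m$ for the objects attached to $m\omega_2$, $m\geq1$.
\begin{enumerate}
\item[(a)] If $m$ and $m'$ are odd, then $V^a_{m+m'}\to V^a_m\otimes V^a_{m'}$ is not injective.
\item[(b)] If $m$ is odd, then $\deg X^a_m<\deg X_m$. In particular, $X^a_m\subset\mathbf P(V^a_m)$ is not a flat degeneration of $X_m\subset\mathbf P(V_m)$.
\item[(c)] If $\g$ is of type $E_7$, $m$ is odd and $m'$ is even, then $X^a_m$ and $X^a_{m'}$ are not equivariantly isomorphic.
\end{enumerate}
\end{thm}

The results in types $A$ and $C$ come with monomial bases of $V^a_\lambda$, indexed by the integral points of lattice polytopes that add as the weights do. These have no analogue in general.

\begin{cor}\label{cor:poly}
In types $E_7$ and $E_8$, let $\Sigma_1$ and $\Sigma_2$ be the sets of exponents of bases of $V^a_1$ and $V^a_2$ given by monomials in the negative root vectors. Then $\Sigma_2$ is not contained in twice the convex hull of $\Sigma_1$. In particular, $\Sigma_2\neq\Sigma_1+\Sigma_1$.
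\end{cor}

The method has a parallel in the work of Gorodski and Thorbergsson~\cite{GT} on taut representations. They replace a global property of orbits by a necessary condition on osculating spaces, and test it by counting how many root vectors are needed to reach a given weight vector. For the lowest weight vector this number is Dadok's invariant $k(\lambda)$, which is additive in $\lambda$. We make a similar count relative to a simple root $\alpha$ and obtain an integer $k_\alpha(m)$. Injectivity in~(a) would force it to be additive as well. For $E_7$, however, we find
\[ k_{\alpha_2}(m)=\lfloor 7m/2\rfloor . \]

To compute $k_\alpha$ we describe matrix coefficients as polynomials of bounded degree along root directions. The same description, used at the first osculating space, settles most of a second problem. Wahl conjectured in~\cite{W} that for ample line bundles $\mathcal L$, $\mathcal M$ on a flag variety $X=G/P$ the \emph{Gaussian map}
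\[ H^0(X\times X,\mathcal I\otimes(\mathcal L\boxtimes\mathcal M))\to H^0(X,\Omega^1_X\otimes\mathcal L\otimes\mathcal M) \]
is surjective, where $\mathcal I$ is the ideal of the diagonal. In Section~\ref{sec:other} we prove the following.

\begin{thm}\label{thm:wahl}
Let $G$ be a simple algebraic group over an algebraically closed field of characteristic $p$. Assume that $p$ is good, that is, $p\neq2$ outside type $A$, $p\neq3$ in the exceptional types, and $p\neq5$ in type $E_8$. Then Wahl's conjecture holds for every $G/P$. If $G$ is simply laced and $P$ is a Borel subgroup, it holds for every $p$.
\end{thm}

Beyond types $A$ and $C$, polytopal bases of $V^a_\lambda$ had been found for $G_2$ in~\cite{Go}, for $B_3$ and some other weights of type $B$ in~\cite{BK}, and for multiples of certain fundamental weights in~\cite{BD}; see also~\cite{FFL3}. The closest negative result is due to Makhlin~\cite{Mak}. He showed that the analogous statements fail for some Schubert varieties of type $A$, although they hold for the ambient flag varieties. The relation between osculating spaces and secant varieties that we use was found by Landsberg and Manivel~\cite{LM} for Hermitian symmetric spaces. We do not decide the remaining cases in types $B$, $D$, $F_4$ and $E_6$, nor flatness for even $m$ in Theorem~\ref{thm:main}.

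Wahl's conjecture was proved in characteristic zero by Kumar~\cite{K}. In positive characteristic it has been approached through Frobenius splittings, following~\cite{LMP}. This gave minuscule varieties in odd characteristic~\cite{BL}, types $A$ and $C$ (\cite{LT,T}), and $G_2$ for $p\geq11$~\cite{H}. Our proof uses good filtrations instead, and it does not produce the splittings conjectured in~\cite{LMP}.

\section{A review of the osculating filtration}\label{sec:review}

We number simple roots as in Bourbaki and denote root vectors by $X_\beta$. Let $v_\lambda\in V_\lambda$ be a highest weight vector, and let $\n$ be the nilradical opposite to the stabilizer of $\CC v_\lambda$. The \emph{$d$th osculating space} is
\[ \OO^d=\UU^d(\g)v_\lambda=\UU^d(\n)v_\lambda, \]
where $\UU^d$ is the usual filtration of the enveloping algebra. It is spanned by the vectors $y^jv_\lambda$ with $y\in\n$ and $j\leq d$. The following result is stated in~\cite{D} and proved in Section~4 of~\cite{GT}. A related invariant appears in Section~\ref{sec:nec}.

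\begin{prop}[Dadok; Gorodski--Thorbergsson]\label{prop:dadok}
Let $\beta_1,\ldots,\beta_s$ be the cascade of strongly orthogonal roots. The least $d$ such that $\OO^d$ contains a lowest weight vector is $k(\lambda)=\sum_i\langle\lambda,\beta_i^\vee\rangle$.
\end{prop}

The space $V^a_\lambda=\bigoplus_d\OO^d/\OO^{d-1}$ is a cyclic module over the symmetric algebra $S(\n)$. Negative root vectors outside $\n$ act on it by zero. Thus $\n$ acts as a vector group, and $X^a_\lambda$ is the closure of its orbit through $[v_\lambda]$ in $\mathbf P(V^a_\lambda)$.

It is convenient to dualize. For $\xi\in V_\lambda^*$ put
\[ f_\xi(y)=\xi(\exp(y)v_\lambda),\qquad y\in\n . \]
The form $\xi$ kills $\OO^{d-1}$ if and only if $f_\xi$ has no terms of degree less than $d$. Hence $(V^a_\lambda)^*$ is the subspace $R_\lambda\subset\CC[\n]$ spanned by the lowest homogeneous parts of the $f_\xi$. The homogeneous coordinate ring of $X^a_\lambda$ is $\bigoplus_r(R_\lambda)^r$, where $(R_\lambda)^r$ is the span of the $r$-fold products. Since $R_\lambda$ contains the constants and the linear forms, the orbit is a copy of $\n$, and $\dim X^a_\lambda=\dim X_\lambda$.

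If $\lambda$ and $\mu$ have the same support, the Cartan embedding induces the map
\[ V^a_{\lambda+\mu}\to V^a_\lambda\otimes V^a_\mu,\qquad \exp(y)v_{\lambda+\mu}\mapsto\exp(y)v_\lambda\otimes\exp(y)v_\mu . \]
Its transpose is multiplication of polynomials. So $R_\lambda R_\mu\subset R_{\lambda+\mu}$, with equality if and only if the map is injective.

We need one fact from classical invariant theory; see~\cite{SK}.

\begin{thm}\label{thm:septic}
There is a nonzero $\mathbf{SL}(7)$-invariant homogeneous polynomial $\Delta$ of degree $7$ on $\Lambda^3\CC^7$.
\end{thm}

\section{A necessary condition for injectivity}\label{sec:nec}

Fix a simple root $\alpha$ with fundamental weight $\omega$, and write $V_m=V_{m\omega}$, $R_m=R_{m\omega}$. Grade $\g=\bigoplus\g_j$ by the coefficient of $\alpha$. Then $\n=\bigoplus_{j>0}\g_{-j}$ is generated by $W=\g_{-1}$, and we identify $W$ with $\n/[\n,\n]$, so that $\CC[W]\subset\CC[\n]$. Let $L$ be the connected subgroup with Lie algebra $\g_0$. The orbit $C=L\cdot X_{-\alpha}$ is an irreducible cone which spans $W$.

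Besides its degree, a monomial on $\n$ has a \emph{depth}, obtained by giving weight $j$ to the coordinates on $\g_{-j}$. The space $R_m$ is graded by both, since it is stable under the maximal torus. The degree is at most the depth, with equality exactly for monomials in $\CC[W]$. We define
\[ H_m=R_m\cap\CC[W],\qquad k_\alpha(m)=\max\{\deg f:0\neq f\in H_m\}. \]

In geometric terms, consider the weights $m\omega-\nu$ where $\alpha$ has coefficient $\ell$ in $\nu$. Their weight vectors lie in $\OO^\ell$, and $k_\alpha(m)$ is the largest $\ell$ for which they do not all lie in $\OO^{\ell-1}$. If $\n$ is abelian, then $k_\alpha(m)=k(m\omega)$ by Proposition~\ref{prop:dadok}.

For $0\neq f\in\CC[W]$ let $\delta(f)$ be the degree in $t$ of $f(w+tx)$ for general $(w,x)\in W\times C$. As $W\times C$ is irreducible, we have $\delta(fg)=\delta(f)+\delta(g)$.

\begin{prop}\label{prop:H}
A nonzero $f\in\CC[W]$ lies in $H_m$ if and only if $\delta(f)\leq m$.
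\end{prop}

\Pf Both conditions define graded subspaces, so let $f$ be homogeneous of degree $\ell$. Suppose that $f$ is the lowest part of $f_\xi$. Replacing $\xi$ by a graded component, we may assume that $f_\xi$ has depth $\ell$. It then has no terms of degree greater than $\ell$, so $f_\xi=f$. Thus $f\in H_m$ if and only if $f$ is itself one of the $f_\xi$.

The module $V_m$ is the quotient of the parabolic Verma module $\UU(\n)\otimes\CC_{m\omega}$ by the submodule generated by the highest weight vector $X_{-\alpha}^{m+1}\otimes1$. The $L$-translates of this vector have the same span as the $x^{m+1}\otimes1$ with $x\in C$. Therefore
\[ V_m=\UU(\n)\Big/\sum_{x\in C}\UU(\n)\,x^{m+1}. \]
Let $\UU(\n)$ act on the polynomial functions on $\exp\n$ by left invariant differential operators. The pairing $(u,f)\mapsto(uf)(1)$ identifies these functions with the graded dual of $\UU(\n)$, and $f_\xi$ corresponds to $u\mapsto\xi(uv_{m\omega})$. So the $f_\xi$ are the functions killed by $x^{m+1}$ for all $x\in C$. On $\CC[W]$ the operator $x$ is the derivative in the direction $x$, and the claim follows. \EPf

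\begin{prop}\label{prop:nec}
If $V^a_{m+m'}\to V^a_m\otimes V^a_{m'}$ is injective, then $H_{m+m'}=H_mH_{m'}$, and hence $k_\alpha(m+m')=k_\alpha(m)+k_\alpha(m')$.
\end{prop}

\Pf We have $R_{m+m'}=R_mR_{m'}$. Depth minus degree is a nonnegative grading of $\CC[\n]$, and we take the components of grade zero. \EPf

Upper bounds for $k_\alpha$ come from adding one contribution for each root direction, as in the formula for $k(\lambda)$, except that the directions need not be orthogonal. Let $\sigma_r\subset W$ be the closure of the set of sums of $r$ elements of $C$. It is irreducible.

\begin{lem}\label{lem:sec}
A homogeneous $f\in\CC[W]$ with $\deg f>r\,\delta(f)$ vanishes on $\sigma_r$.
\end{lem}

\Pf For $x_1,\ldots,x_r\in C$, the homogeneous polynomial $f(t_1x_1+\cdots+t_rx_r)$ has degree at most $\delta(f)$ in each $t_i$. So it is zero. \EPf

\section{The computation of the invariant}\label{sec:comp}

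From now on $\alpha=\alpha_2$. Deleting $\alpha_2$ from the diagram $E_n$, $n=7,8$, leaves $A_{n-1}$, and $\alpha_2$ is joined to its third vertex. Hence $W=\Lambda^3\CC^n$ as an $\mathbf{SL}(n)$-module, and $C$ is the cone of nonzero decomposable trivectors. We denote the coordinates on $W$ by $\varphi_{ijk}$.

\subsection{The case where $\g$ is of type $E_7$}

The description of $\sigma_3$ in the next lemma is known; see~\cite{AOP}. We include the short argument.

\begin{lem}\label{lem:delta}
The polynomial $\Delta$ is irreducible, its zero set is $\sigma_3$, and $\delta(\Delta)=2$.
\end{lem}

\Pf The group $\mathbf{SL}(7)$ is connected and has no nontrivial characters, so it fixes every irreducible factor of $\Delta$. Invariance under the center forces the degree of such a factor to be divisible by $7$. Hence $\Delta$ is irreducible.

Invariance under the diagonal matrices shows that each of the indices $1,\ldots,7$ occurs exactly three times in every monomial of $\Delta$. So $\partial^3\Delta/\partial\varphi_{123}^3$ is a quartic form on $\Lambda^3\langle e_4,\ldots,e_7\rangle$. It is invariant under $\mathbf{SL}(4)$, which has a dense orbit on that space, so it is zero. As $\mathbf{SL}(7)$ is transitive on $C$, we get $\delta(\Delta)\leq2$. By Lemma~\ref{lem:sec}, $\Delta$ vanishes on $\sigma_3$.

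Next take a basis $a_1,a_2,a_3,b_1,b_2,b_3,c$ of $\CC^7$ and the subspaces
\[ P_1=\langle a_1,a_2,a_3\rangle,\quad P_2=\langle b_1,b_2,b_3\rangle,\quad P_3=\langle a_1+b_1,a_2+b_2,c\rangle . \]
At a corresponding point of $C^3$, the differential of the addition map has image $\sum_i\Lambda^2P_i\wedge\CC^7$. Let $\psi$ be a $3$-form that kills this image. The conditions from $P_1$ and $P_2$ give $\psi=\sum\psi_{ij}\,a_i^*\wedge b_j^*\wedge c^*$. The conditions $\psi(a_i+b_i,\cdot\,,c)=0$ for $i=1,2$ make the first two rows and columns of $(\psi_{ij})$ vanish. So the image has codimension at most one, and therefore so has $\sigma_3$. It follows that $\sigma_3$ is the irreducible hypersurface $\Delta=0$.

Finally, $\sigma_3$ is not stable under all translations by elements of $C$, because $C$ spans $W$. Hence $\sigma_4=W$. Lemma~\ref{lem:sec} with $r=4$ now excludes $\delta(\Delta)\leq1$. \EPf

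\begin{prop}\label{prop:k}
We have $k_{\alpha_2}(m)=\lfloor7m/2\rfloor$. The component of $H_m$ of top degree is spanned by $\Delta^{m/2}$ if $m$ is even, and has dimension greater than one if $m$ is odd.
\end{prop}

\Pf Let $0\neq f\in H_m$ be homogeneous, and write $f=\Delta^jg$ with $g$ not divisible by $\Delta$. By Proposition~\ref{prop:H} and Lemma~\ref{lem:delta}, we have $0\leq\delta(g)\leq m-2j$, and $g$ does not vanish on $\sigma_3$. Lemma~\ref{lem:sec} gives $\deg g\leq3(m-2j)$, so
\[ \deg f\leq3m+j\leq3m+\lfloor m/2\rfloor=\lfloor7m/2\rfloor . \]
If $m$ is even, equality holds exactly for the multiples of $\Delta^{m/2}$.

For odd $m$, let $q_k$ be the Pfaffian of the skew $6\times6$ matrix $(\varphi_{ijk})_{i,j\neq k}$. The contraction $\gamma$ of a decomposable trivector with $e_k^*$ satisfies $\gamma\wedge\gamma=0$, so $\delta(q_k)\leq1$. The cubics $q_1,\ldots,q_7$ have distinct weights. Hence the polynomials $\Delta^{(m-1)/2}q_k$ are linearly independent elements of $H_m$ of degree $(7m-1)/2$. \EPf

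\subsection{The case where $\g$ is of type $E_8$}

We reduce this case to the previous one. For a positive root $\beta=\sum c_i\alpha_i$ with $c_2>0$, give the coordinate on $\n$ dual to $X_{-\beta}$ the \emph{excess} $c_2-1+c_8$. Setting $c_8=0$, we use the same definition for $E_7$. Excess is a nonnegative grading of $\CC[\n]$, and $R_m$ is graded by degree and excess.

\begin{lem}\label{lem:excess}
In both types, the component of $R_m$ of excess zero is the space $H_m\subset\CC[\Lambda^3\CC^7]$ of Proposition~\ref{prop:k}.
\end{lem}

\Pf For $E_7$ this is the definition. For $E_8$, the polynomials of excess zero are those that factor through the projection $\Lambda^3\CC^8\to\Lambda^3\CC^7$. This projection maps the decomposable trivectors onto the decomposable trivectors, zero included. So pulling back does not change $\delta$, and Proposition~\ref{prop:H} applies. \EPf

\section{The proof of the main theorem}\label{sec:proof}

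\emph{Proof of Theorem~\ref{thm:main}.} (a)~The polynomial $\Delta^{(m+m')/2}\in R_{m+m'}$ has excess zero and degree $7(m+m')/2$. By Proposition~\ref{prop:k} and Lemma~\ref{lem:excess}, an element of $R_mR_{m'}$ of excess zero has degree at most
\[ \frac{7m-1}2+\frac{7m'-1}2=\frac{7(m+m')}2-1 . \]
Hence $R_mR_{m'}\neq R_{m+m'}$.

(b)~Choose an integer $K$ larger than every degree occurring in $R_m$, and grade $\CC[\n]$ by
\[ u=\mbox{degree}-K\cdot\mbox{excess}. \]
The components of $R_m$ of positive excess have $u<0$. So the values of $u$ on $R_m$ lie in an interval $[c-b,c]$, where $c=(7m-1)/2$ and $b\geq0$ is an integer. On the other hand, $\Delta^m\in R_{2m}$ has $u=2c+1$.

Put $q=2b+3$. For every $r\geq1$ the space $R_{qrm}$ contains both
\[ (R_m)^{qr}\qquad\mbox{and}\qquad\Delta^{m(b+1)r}(R_m)^r . \]
On the first $u\leq qrc$, and on the second
\[ u\geq(b+1)r(2c+1)+r(c-b)=qrc+r . \]
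So these subspaces meet in zero. If $h(r)=\dim(R_m)^r$ is the Hilbert function of $X^a_m$, we obtain
\[ \dim V_{qrm}\geq h(qr)+h(r). \]
The Hilbert function of $X_m$ is $r\mapsto\dim V_{rm}$, and both varieties have dimension $N=\dim\n$. Comparing leading coefficients gives
\[ \deg X_m\geq(1+q^{-N})\deg X^a_m . \]
The degree is constant in a flat projective family, so (b) follows.

(c)~Take $K$ as in (b), large enough for both $R_m$ and $R_{m'}$. Let $\tau_t$ be the linear automorphism of $\n$ that multiplies each coordinate of grade $u$ by $t^u$. For general $y\in\n$, the limit of $[\exp(\tau_ty)v]$ as $t\to\infty$ is given by evaluating at $y$ the component of largest $u$. This is the top component of $H_m$ or of $H_{m'}$, respectively. By Proposition~\ref{prop:k}, the limit in $X^a_{m'}$ does not depend on $y$, whereas the limit in $X^a_m$ does.

An equivariant isomorphism $X^a_{m'}\to X^a_m$ would match the open orbits. After composition with a translation it would be the identity on $\n$, and so it would match these limits. This is a contradiction. \EPf

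\emph{Proof of Corollary~\ref{cor:poly}.} Only root vectors in $\n$ occur in the bases, and degree and excess are linear functions of the exponent. The number of elements of $\Sigma_m$ with given degree and excess is the dimension of the corresponding component of $R_m$. So $\Sigma_2$ contains a point of excess zero and degree $7$. A point of excess zero in the convex hull of $\Sigma_1$ is a convex combination of points of $\Sigma_1$ of excess zero, and therefore has degree at most $3$. \EPf

\section{An application to Gaussian maps}\label{sec:other}

In this section the characteristic is arbitrary, and we may take $G$ simply connected. Let $I$ index the simple roots of the Levi subgroup of $P$. The ample bundles $\mathcal L$, $\mathcal M$ correspond to weights $\lambda=\sum\lambda_i\omega_i$ and $\mu=\sum\mu_i\omega_i$ whose coefficients are zero for $i\in I$ and positive for $i\notin I$. Let $U$ be the maximal unipotent subgroup of the negative roots, and $x_i(t)$ the root subgroup of $-\alpha_i$.

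The description of the $f_\xi$ in the proof of Proposition~\ref{prop:H} takes the following form: \emph{$H^0(X,\mathcal L)$ consists of the regular functions $f$ on $U$ such that $f(ux_i(t))$ has degree at most $\lambda_i$ in $t$, for all $u$ and $i$.} Indeed, $U$ is the big cell of $G/B$. The curves $ux_i(t)$ close up to lines on which the pullback of $\mathcal L$ has degree $\lambda_i$, and their points at infinity are dense in the $i$th boundary divisor. So the condition says that the section has no poles.

For a regular function $F$ on $U$, let $l_i(F)$ and $r_i(F)$ be the degrees in $t$ of $F(x_i(t)u)$ and $F(ux_i(t))$. If $l_i(F)\leq\lambda_i$ and $r_i(F)\leq\mu_i$ for all $i$, then $F(u_1^{-1}u_2)$ is a $U$-invariant section of $\mathcal L\boxtimes\mathcal M$. If moreover $F(1)=0$, it vanishes on the diagonal, and its Gaussian image has the value $dF_1$ at the base point.

The next lemma is standard in the theory of good filtrations. It reduces the problem to constructing one such function for each relevant root, in the spirit of the root components in~\cite{K}.

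\begin{lem}\label{lem:good}
Let $\phi:M\to M'$ be a homomorphism of finite-dimensional $G$-modules, where $M$ has a good filtration. If $\phi(M^U)=(M')^U$, then $\phi$ is surjective.
\end{lem}

\Pf By conjugation we may pass to the positive unipotent subgroup. For a saturated set $\pi$ of dominant weights, let $M_\pi$ be the largest submodule whose composition factors have their highest weights in $\pi$. Let $\nu$ be maximal in $\pi$, and put $\pi'=\pi\setminus\{\nu\}$. Then $M_\pi/M_{\pi'}$ is a direct sum of copies of the induced module $\nabla(\nu)$, and $\nabla(\nu)$ is the injective hull of its socle among the modules belonging to $\pi$ (\cite{J}, Chapters II.4 and II.A).

The socle of $Q=M'_\pi/M'_{\pi'}$ is isotypic of highest weight $\nu$. So $Q$ embeds in a direct sum of copies of $\nabla(\nu)$ with the same $\nu$-weight space. The $\nu$-weight spaces of $M_\pi/M_{\pi'}$ and $Q$ are the spaces of unipotent invariants of weight $\nu$ in $M$ and $M'$, so $\phi$ is onto in weight $\nu$. The endomorphisms of $\nabla(\nu)$ are scalars, hence $M_\pi/M_{\pi'}\to Q$ is onto. Induction on $\pi$ concludes the proof. \EPf

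\begin{lem}\label{lem:F}
Under the hypotheses of Theorem~\ref{thm:wahl}, let $\beta$ be a positive root outside the Levi subgroup. Assume that $\lambda+\mu-\beta$ is dominant and that $\beta-\alpha_i$ is not a root for $i\in I$. Then there is a regular function $F$ on $U$ with $F(1)=0$, $l_i(F)\leq\lambda_i$ and $r_i(F)\leq\mu_i$, such that $dF_1$ is a nonzero multiple of the coordinate dual to $X_{-\beta}$.
\end{lem}

\Pf {\sc The general case.} Suppose that no $\beta-2\alpha_i$ is a positive root. Choose $j\notin I$ such that the coefficient of $\alpha_j$ in $\beta$ is nonzero in the field. This is possible if $p$ is good. It is also possible if $I$ is empty, since a root is primitive in the root lattice. Let $h$ be the $j$th fundamental coweight in the Lie algebra of the adjoint group, and let $F(u)$ be the coefficient of $X_{-\beta}$ in $\mathrm{Ad}(u)h$. Then $dF_1(X_{-\beta})=\beta(h)\neq0$. From $\mathrm{Ad}(x_i(t))h=h+t\alpha_i(h)X_{-\alpha_i}$ we get $r_i(F)\leq\delta_{ij}$. Also $l_i(F)$ is at most the largest $s$ for which $\beta-s\alpha_i$ is zero or a positive root. This is at most one, and it is zero for $i\in I$.

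{\sc The remaining roots.} In the standard coordinates $\theta_i$, these are $\theta_a+\theta_n$ in $B_n$ and $2\theta_a$ in $C_n$, with $a<n$; the roots $\theta_1-\theta_a$ ($a>1$) and $\theta_a+\theta_4$ ($a<4$) in $F_4$; and $2\alpha_1+\alpha_2$, $3\alpha_1+\alpha_2$ in $G_2$. For the roots in the following table, let $F(u)$ be the coefficient of $v_{\eta-\beta}$ in $uv_\eta$, for weight vectors of the indicated module.
\[ \begin{array}{|c|c|c|c|c|c|}
\hline
 & \beta & \mbox{module} & \eta & \sum l_i\omega_i & \sum r_i\omega_i\\
\hline
B_n & \theta_a+\theta_n,\ a<n-1 & \mbox{spin} & \beta-\omega_n & \omega_n & \omega_a+\omega_n\\
B_n & \theta_{n-1}+\theta_n & \mbox{spin} & \beta-\omega_n & \omega_n & \omega_n\\
C_n & 2\theta_a & \dim 2n & \theta_a & \omega_a & \omega_a\\
F_4 & \theta_1-\theta_2 & \dim 26 & \theta_1 & \omega_4 & \omega_4\\
F_4 & \theta_1-\theta_3 & \dim 26 & \theta_1 & \omega_1+\omega_4 & \omega_4\\
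F_4 & \theta_1-\theta_4 & \dim 26 & \theta_1 & \omega_2+\omega_4 & \omega_4\\
G_2 & 2\alpha_1+\alpha_2 & \dim 7 & \omega_1 & \omega_1 & \omega_1\\
G_2 & 3\alpha_1+\alpha_2 & \dim 7 & \omega_1 & 2\omega_1 & \omega_1\\
\hline
\end{array} \]
The last two columns are upper bounds, read off from the strings of weights $\eta-\beta+s\alpha_i$ and $\eta-s\alpha_i$. In each row $\eta$ is extremal and $\langle\eta,\beta^\vee\rangle$ is $1$ or $2$, so $X_{-\beta}v_\eta\neq0$ because $p\neq2$. Whenever $\omega_i$ appears in the last two columns, $\beta-\alpha_i$ is a root, so $i\notin I$ and $\lambda_i,\mu_i\geq1$. This suffices except in the last row. There dominance gives $\lambda_1+\mu_1\geq3$, and we use either $F(u)$ or $F(u^{-1})$.

The roots $\theta_2+\theta_4$ and $\theta_3+\theta_4$ of $F_4$ lie in the Levi subgroup of type $B_3$. For these we pull back the functions in the first two rows along the projection of $U$ to that subgroup.

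Finally let $\beta=\theta_1+\theta_4$ in $F_4$. Here $\beta-\alpha_3=\theta_1$ is a root, so $3\notin I$. Write $U=U_0\ltimes U_1$, where $U_0$ is generated by $x_1,x_2,x_4$ and $U_1$ corresponds to the roots involving $\alpha_3$. The weights $\eta=\frac12(1,1,-1,1)$ and $\eta'=\frac12(1,-1,1,1)$ of the $26$-dimensional module add up to $\beta$. Using the invariant symmetric form, put
\[ F(u)=(v_{\eta'},uv_\eta)-(v_\eta,uv_{\eta'}),\qquad u\in U_1 . \]
The only weight among the $\eta-\alpha_i$ and $\eta'-\alpha_i$ with $i\neq3$ is $\eta-\alpha_1=\eta'$. So $U_0$ fixes $v_\eta\wedge v_{\eta'}$, and $F$ is invariant under conjugation by $U_0$. It therefore extends to a $U_0$-bi-invariant function on $U$. Both $x_3(t)v_\eta$ and $x_3(t)v_{\eta'}$ have degree one in $t$, so $l_3(F),r_3(F)\leq1$. Moreover $dF_1(X_{-\beta})=2(v_{\eta'},X_{-\beta}v_\eta)\neq0$. \EPf

\emph{Proof of Theorem~\ref{thm:wahl}.} By Mathieu's theorem~\cite{Mat}, the module $H^0(\mathcal L)\otimes H^0(\mathcal M)$ has a good filtration. Multiplication is the projection onto its top factor $H^0(\mathcal L\otimes\mathcal M)$. So the kernel, which is the source of the Gaussian map, has a good filtration too. By Lemma~\ref{lem:good}, it suffices to reach every nonzero $U$-invariant weight vector $s$ in the target.

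Such a section is determined by its value at the base point. This value is a weight vector of the cotangent space, hence a multiple of the coordinate dual to some $X_{-\beta}$. The weight $\beta-\lambda-\mu$ of $s$ is antidominant, since $s$ is $U$-invariant. The value is also fixed by $x_i(t)$ for $i\in I$. In good characteristic the Chevalley structure constants do not vanish, so $\beta-\alpha_i$ is not a root for $i\in I$; for a Borel subgroup this condition is empty. Lemma~\ref{lem:F} now gives a $U$-invariant section whose Gaussian image is a nonzero multiple of $s$. \EPf

\end{document}
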